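\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\isom}{\overset{\sim}{\rightarrow}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\Lt}{\widetilde{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ur}{\mathrm{ur}}

\title[Homomorphisms preserving crystalline representations]{Geometricity of homomorphisms of local Galois groups which preserve crystalline representations.}
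\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\pagestyle{plain}
\footnote{2020 Mathematics Subject Classification 11S20 (primary), 11F80, 11F85 (secondary).}

\begin{abstract}
Let $K$ and $L$ be $p$-adic fields. We prove that a continuous homomorphism $G_K\rightarrow G_L$ which pulls back crystalline representations to Hodge-Tate representations is either induced by an embedding of fields or trivial on wild inertia. This strengthens theorems of Mochizuki and Hoshi, in which the homomorphism is open and the hypothesis involves representations that become crystalline only over ramified extensions. The result also holds for the maximal pro-$p$ quotient of $G_L$, and it implies that a $p$-adic field is determined functorially by its tensor category of crystalline lattices. The main step is to compute how the pulled back Sen weights vary along the infinite fern.
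\end{abstract}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction.}
\subsection{Background.}
Let $K$ and $L$ be finite extensions of $\Qp$, with absolute Galois groups $G_K=\Gal(\overline{K}/K)$ and $G_L=\Gal(\overline{L}/L)$. These groups can be isomorphic although the fields are not \cite{JR79}. A basic problem of local anabelian geometry is therefore to recognize the homomorphisms $G_K\rightarrow G_L$ which come from field theory.

We treat some quotients of $G_L$ at the same time. Fix a Galois extension $\Lt\subseteq\overline{L}$ of $L$ which is \emph{$p$-closed}, i.e. which has no cyclic extension of degree $p$, and set $\Pi:=\Gal(\Lt/L)$. The main examples of $\Pi$ are $G_L$ and its maximal pro-$p$ quotient. A continuous homomorphism $\alpha:G_K\rightarrow\Pi$ is called \emph{geometric} if there is a $\Qp$-embedding $\iota:\Lt\hookrightarrow\overline{K}$ such that
$$g\circ\iota=\iota\circ\alpha(g)\quad\text{for all }g\in G_K.$$
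In this case $\iota(L)\subseteq K$, and we say that $\iota$ induces $\alpha$. A representation of $\Pi$ is called crystalline if it is crystalline as a representation of $G_L$. Our main result is the following (see Theorem \ref{main}).

\begin{thm}\label{A}
For a continuous homomorphism $\alpha:G_K\rightarrow\Pi$, the following conditions are equivalent.
\begin{itemize}
\item[(i)] Either $\alpha$ is geometric, or $\alpha$ is trivial on the wild inertia group of $K$.
\item[(ii)] For every crystalline representation $V$ of $\Pi$, the representation $\alpha^*V$ is Hodge-Tate.
\item[(iii)] For every crystalline representation $V$ of $\Pi$, the Sen weights of $\alpha^*V$ are integers.
\end{itemize}
If $\Pi=G_L$, they are also equivalent to the following condition.
\begin{itemize}
\item[(iv)] For every crystalline representation $V$ of $\Pi$, the Sen weights of $\alpha^*V$ are algebraic over $\mathbb{Q}$.
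\end{itemize}
A geometric homomorphism is induced by a unique embedding.
\end{thm}

The second alternative in (i) does occur, for instance for the homomorphisms which factor through the unramified quotient of $G_K$. It is impossible when $\alpha$ is open (Corollary \ref{open}).

Mochizuki \cite{Mo97} proved that an isomorphism $G_K\isom G_L$ is geometric if it respects the ramification filtrations. Versions of this theorem for filtered pro-$p$ quotients and for filtered solvable quotients are due to Abrashkin \cite{Ab10} and Hyeon \cite{Hy24}. In \cite[Theorem 3.5]{Mo12}, Mochizuki gave several Hodge-theoretic criteria for an open homomorphism to be geometric. The result closest to ours is due to Hoshi \cite{Ho13}: an \emph{open} homomorphism $G_K\rightarrow G_L$ is geometric if it pulls back \emph{every Hodge-Tate} representation to a Hodge-Tate representation. See Murotani \cite{Mu22} for variants with perfect residue fields.

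These theorems leave two questions. Is openness necessary? And does it suffice to test the representations with good reduction, that is, the crystalline representations of $G_L$ itself? We have not seen these questions stated in print, and to our knowledge the answer to the second was unknown even for automorphisms of $G_{\Qp}$. Theorem \ref{A} answers both. Examples of isomorphisms which turn a crystalline representation into one that is not Hodge-Tate are given in \cite[\S6.1]{Jo20} and \cite{Ko26}. By Theorem \ref{A}, every non-geometric isomorphism $G_K\isom G_L$ does so, and even produces a transcendental Sen weight.

The answers to both questions are used in the following application (see Theorem \ref{tannaka}). Let $\cC_K$ be the tensor category of $G_K$-stable $\Zp$-lattices in crystalline representations. By Bhatt-Scholze \cite{BS23}, it is equivalent to the category of prismatic $F$-crystals on $\mathcal{O}_K$. We call a functor exact if it preserves short exact sequences of lattices.

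\begin{thm}\label{B}
Let $F:\cC_L\rightarrow\cC_K$ be an exact $\Zp$-linear tensor functor. Then either all the values of $F$ are unramified, or $F$ is isomorphic to the restriction functor along a unique embedding $L\hookrightarrow K$. In particular, every $\Zp$-linear tensor equivalence $\cC_L\isom\cC_K$ comes from a unique isomorphism $L\isom K$.
\end{thm}

Mochizuki and Hoshi construct the embedding from the weights of the pulled back Lubin-Tate characters of all the finite extensions $M$ of $L$. Our last step follows this idea. The difficulty is that a representation induced from $M$ is not crystalline if $M/L$ is ramified, so our hypothesis says nothing about it. Crystalline points are Zariski dense in deformation spaces, but integrality of Sen weights is not a Zariski closed condition. We therefore convert the hypothesis into a differential equation, which does pass to the Zariski closure. For this we use the infinite fern of Gouv\^ea-Mazur \cite{GM98}, in the local form developed by Colmez \cite{Co08}, Kisin \cite{Ki10}, Chenevier \cite{Ch11} and Nakamura \cite{Na13}, \cite{Na14}, together with the density theorem of B\"ockle-Iyengar-Pa\v{s}k\={u}nas \cite{BIP23}.

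\subsection{Overview}
In \S2 we collect the known results that we need.

In \S3 we fix $\alpha$ satisfying (iii) or (iv). To a representation $V$ of $\Pi$ we attach the power series
$$\Phi(V):=\sum_k e^{kT},$$
where $k$ runs over the Sen weights of $\alpha^*V$ at a fixed embedding of $K$. It varies analytically with $V$, and the hypothesis forces it to be constant on every disc of crystalline representations. We compute its derivative along trianguline deformations in three steps. First, since crystalline points accumulate in trianguline families, the derivative is a sum of contributions $c_i$, one for each parameter $\delta_i$ of the triangulation. Next, $c_i$ depends only on the character $\delta_i$, and not on $V$. Indeed, if $V$ and $V'$ share a parameter, then $V\oplus V'$ has a projective line of triangulations, and we apply the first step to all of them. Finally, tensor products give a functional equation which determines $c_i$. The infinite fern then yields the following statement (see Theorem \ref{rigid}).

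\begin{thm}\label{C}
There exist an embedding $\tau_0:L\hookrightarrow\Qpbar$ and a constant $\kappa\in\Qpbar$ with the following property. Put $\Phi_0(V):=\sum_k e^{\kappa kT}$, where $k$ runs over the Sen weights of $V$ at $\tau_0$. Then the differential of $\Phi-\Phi_0$ vanishes at every unobstructed representation of $\Pi$.
\end{thm}

In \S4 we apply this to the representations induced from small $p$-adic powers of Lubin-Tate characters, and we deduce Theorems \ref{A} and \ref{B}.

\subsection*{Notation.}
The prime $p$ is arbitrary. Embeddings of fields are $\Qp$-linear, and homomorphisms of topological groups are continuous. We write $\Qpbar:=\overline{K}$, and we do not identify $\overline{L}$ with this field. The inclusion of a subfield into $\Qpbar$ is denoted by $\mathrm{id}$. The coefficient field $E\subseteq\Qpbar$ is a finite extension of $\Qp$, which we enlarge whenever necessary. For an affinoid $E$-algebra $A$, an $A$-representation is a finite free $A$-module with a continuous linear action. We put $E[\varepsilon]:=E[X]/(X^2)$, and we normalize the logarithm by $\log p=0$.

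For a finite extension $M$ of $\Qp$, let $\Sigma_M$ be the set of its embeddings into $\Qpbar$, $v_M$ its normalized valuation, and $\mu(M)$ its group of $p$-power roots of unity. We regard characters of $G_M$ as characters of $M^{\times}$ by the reciprocity map which sends uniformizers to geometric Frobenius elements. If $L\subseteq M\subseteq\Lt$, we put $\Pi_M:=\Gal(\Lt/M)$. Since $\Lt$ is $p$-closed, a homomorphism from $G_M$ factors through $\Pi_M$ as soon as the image of $\Gal(\overline{L}/\Lt)$ is a pro-$p$ group.

Let $\pi$ be a uniformizer of $L$ and $q=p^f$ the order of its residue field. Let $v$ be the valuation of $\Qpbar$ with $v(\tau(\pi))=1$ for $\tau\in\Sigma_L$. We write $\ur(\phi)$ for the unramified character of $L^{\times}$ with value $\phi$ at $\pi$, and $x^{\mathbf{k}}:=\prod_{\tau}\tau^{k_{\tau}}$ for $\mathbf{k}\in\mathbb{Z}^{\Sigma_L}$. The cyclotomic character has weight $1$.

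\section{Review of Sen weights and trianguline representations}

Nothing in this section is new. The results of \cite{Na13} and \cite{Na14} are stated there for $B$-pairs, which are equivalent to $(\varphi,\Gamma)$-modules by \cite{Be08}.

\subsection{review of Sen weights}
Let $M$ be a finite extension of $\Qp$, let $\sigma\in\Sigma_M$, and let $U$ be an $A$-representation of $G_M$. The $\sigma$-component of the Sen polynomial of $U$ is a monic polynomial over $A$ (\cite{Se88}, \cite[\S2]{Ki03}). If $\Theta$ is any matrix with this characteristic polynomial, we put
$$\ch_{\sigma}(U):=\mathrm{tr}\exp(T\Theta)\in A[[T]].$$
This series is compatible with base change in $A$, additive in exact sequences, and multiplicative in tensor products. It does not change if we restrict $U$ to a finite extension of $M$ and extend $\sigma$. The series $e^{aT}$ for $a\in\Qpbar$ are linearly independent over $\Qpbar[T]$. Hence, for $A=E$, the series $\ch_{\sigma}(U)$ determines the Sen weights at $\sigma$ with their multiplicities.

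The space $\Hom(M^{\times},\Qpbar)$ has the basis consisting of $v_M$ and of $\ell_{\sigma}:=\log\circ\,\sigma$ for $\sigma\in\Sigma_M$. We denote by $k_{\sigma}(\psi)$ the coefficient of $\ell_{\sigma}$ in $\psi$. It depends only on the restriction of $\psi$ to an open subgroup of $\mathcal{O}_M^{\times}$. For a character $\delta:M^{\times}\rightarrow A^{\times}$ we can therefore put $k_{\sigma}(\delta):=k_{\sigma}(\log\delta)\in A$. If $\delta$ is a character of $G_M$, this is its Sen weight at $\sigma$ \cite[Proposition 3.3]{Na14}.

\subsection{review of trianguline representations}
Let $\cR_A$ be the Robba ring of $L$ with coefficients in $A$. There is a fully faithful exact tensor functor $V\mapsto D(V)$ from $A$-representations of $G_L$ to $(\varphi,\Gamma)$-modules over $\cR_A$. It commutes with base change, and $\rH^i(G_L,V)=\rH^i(D(V))$. Each character $\delta:L^{\times}\rightarrow A^{\times}$ defines a module $\cR_A(\delta)$ of rank one, which is $D(\delta)$ when $\delta$ is a character of $G_L$. For these facts, see \cite[\S2, \S6.2]{KPX14}. We write $\cR:=\cR_E$ and
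$$H:=\rH^1(\cR)=\Hom(L^{\times},E).$$
We also put
$$\mathcal{S}:=\{(x^{\mathbf{k}}\ur(q^{-1}))^{\pm1}\mid \mathbf{k}\in\mathbb{Z}_{\geqq1}^{\Sigma_L}\}.$$
This set does not contain the trivial character, and it has only finitely many elements $\delta$ with a given value of $v(\delta(\pi))$.

\begin{thm}\label{families}
Let $D$ be a $(\varphi,\Gamma)$-module over $\cR_A$.
\begin{itemize}
\item[(1)] The cohomology of $D$ vanishes in degrees greater than $2$. It is computed by a perfect complex of $A$-modules which commutes with derived base change.
\item[(2)] If the fiber of $D$ at a point of $\mathrm{Spm}(A)$ comes from a representation of $G_L$, then so does the restriction of $D$ to an affinoid neighborhood of this point.
\item[(3)] If $\delta:L^{\times}\rightarrow E^{\times}$ is not in $\mathcal{S}$, then $\rH^2(\cR(\delta))=0$.
\end{itemize}
\end{thm}
\begin{proof}
Part (1) is contained in the main theorem of \cite{KPX14}, part (2) is \cite[Theorem 0.2]{KL10}, and part (3) follows from \cite[Proposition 6.2.8]{KPX14}.
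\end{proof}

A \emph{triangulation} of an $A$-representation $V$ with parameters $\delta_1,\dots,\delta_n$ is a filtration $\cF:0=D_0\subseteq D_1\subseteq\cdots\subseteq D_n=D(V)$ with $D_i/D_{i-1}\isom\cR_A(\delta_i)$. In this case
\begin{equation}\label{sentri}
\ch_{\tau}(V)=\sum_i e^{k_{\tau}(\delta_i)T}\qquad(\tau\in\Sigma_L).
\end{equation}
We call a character \emph{algebraic} if it has the form $x^{\mathbf{k}}\ur(\phi)$. If $V$ is a crystalline $E$-representation, its triangulations correspond to the complete $\varphi$-stable flags of $D_{\mathrm{cris}}(V)$. The parameters are then $x^{\mathbf{k}_i}\ur(\phi_i)$, where $\phi_i$ is the eigenvalue of $\varphi^f$ on the $i$-th graded piece, and the Hodge filtration induced on this piece jumps at $-\mathbf{k}_i$.

\begin{defn}
A tuple of characters is \emph{generic} if no quotient of two of its members lies in $\mathcal{S}$. A \emph{good pair} $(V,\cF)$ consists of an $E$-representation $V$ of $\Pi$ and a triangulation $\cF$ whose parameters are algebraic and form a generic tuple.
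\end{defn}

The parameters of a good pair may be repeated, and $V$ need not be crystalline. If $V$ is a crystalline representation of $\Pi$ with $\phi_i/\phi_j\not=q$ for all $i,j$, then every triangulation of $V$ gives a good pair.

\begin{lemma}\label{cris}
Suppose that an $E$-representation $V$ has a triangulation with generic algebraic parameters such that $k_{\tau}(\delta_1)>\cdots>k_{\tau}(\delta_n)$ for all $\tau\in\Sigma_L$. Then $V$ is crystalline.
\end{lemma}
\begin{proof}
This is \cite[Lemma 3.14]{Na14}.
\end{proof}

For a good pair $(V,\cF)$, let $\mathfrak{b}(\cF)$ and $\mathfrak{n}(\cF)$ be the $(\varphi,\Gamma)$-modules of the $\cR$-linear endomorphisms of $D(V)$ which send each $D_i$ into $D_i$ and into $D_{i-1}$, respectively. The space $\rH^1(\mathfrak{b}(\cF))$ classifies the deformations of $(V,\cF)$ over $E[\varepsilon]$. By Theorem \ref{families} (3) and d\'evissage, $\rH^2(\mathfrak{n}(\cF))=0$. So we have an exact sequence
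\begin{equation}\label{borel}
\rH^1(\mathfrak{n}(\cF))\rightarrow\rH^1(\mathfrak{b}(\cF))\rightarrow H^n\rightarrow0.
\end{equation}
A class with image $(\psi_i)_i$ gives a deformation with parameters $\delta_i(1+\varepsilon\psi_i)$.

\subsection{review of the infinite fern}
A crystalline representation of dimension $n$ is called \emph{benign} if $\phi_i/\phi_j\not=1,q$ for $i\not=j$, and each of its $n!$ triangulations satisfies $k_{\tau}(\delta_1)>\cdots>k_{\tau}(\delta_n)$ for all $\tau$. Let $\bar{\rho}$ be any $n$-dimensional representation of $G_L$ over the residue field of $E$, and let $\mathcal{X}_{\bar{\rho}}$ be the rigid generic fiber of its framed deformation ring.

\begin{thm}\label{fern}
The following hold.
\begin{itemize}
\item[(1)] If $V$ is benign, then $\rH^1(G_L,\End(V))$ is spanned by the images of the spaces $\rH^1(\mathfrak{b}(\cF))$, where $\cF$ runs over the triangulations of $V$.
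\item[(2)] The benign points are Zariski dense in $\mathcal{X}_{\bar{\rho}}$.
\item[(3)] The tangent space of $\mathcal{X}_{\bar{\rho}}$ at a point $V$ is the space of cocycles $Z^1(G_L,\End(V))$. Its dimension is $n^2([L:\Qp]+1)+\dim\rH^2(G_L,\End(V))$.
\end{itemize}
\end{thm}
\begin{proof}
Part (1) is due to Chenevier \cite[Theorem 3.19]{Ch11} for $L=\Qp$ and to Nakamura \cite{Na13} in general; see \cite[Theorem 2.9]{Na14}. By the main theorem of \cite{BIP23}, the crystalline points with distinct weights at each embedding are Zariski dense in $\mathcal{X}_{\bar{\rho}}$. Every neighborhood of such a point contains a benign point by \cite[Lemma 4.2]{Na14}, whose proof takes place on the framed crystalline deformation space and uses no condition on $\bar{\rho}$. This gives (2). Part (3) follows from \cite[Lemma 2.3.3, Proposition 2.3.5]{Ki09} and the Euler characteristic formula.
\end{proof}

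\section{Variation of the pulled back Sen weights}

In this section we fix $\alpha:G_K\rightarrow\Pi$. We assume either that condition (iii) of Theorem \ref{A} holds, or that $\Pi=G_L$ and condition (iv) holds. For an $A$-representation $V$ of $\Pi$, we put
$$\Phi(V):=\ch_{\mathrm{id}}(\alpha^*V)\in A[[T]].$$
If $V$ is a crystalline $E$-representation, the coefficients of $\Phi(V)$ are algebraic numbers. An analytic function on a disc which takes only countably many values is constant. Hence
\begin{equation}\label{constant}
\text{$\Phi$ is constant on any family of crystalline representations over a disc.}
\end{equation}

Let $V$ be an $E$-representation of $\Pi$. A class $\xi\in\rH^1(G_L,\End(V))$ defines a deformation $V_{\xi}$ over $E[\varepsilon]$, which again factors through $\Pi$. We define a linear map $\lambda_V:\rH^1(G_L,\End(V))\rightarrow E[[T]]$ by
$$\Phi(V_{\xi})=\Phi(V)+\varepsilon\lambda_V(\xi).$$
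It is the differential of $\Phi$ on the deformation space. Our goal is to compute it.

\subsection{the weights of characters}
Let $M\subseteq\Lt$ be a finite extension of $L$. Each $\psi\in\Hom(M^{\times},\Qpbar)$ is a homomorphism on $\Pi_M$, so $\psi\circ\alpha$ is a homomorphism on the open subgroup $\alpha^{-1}(\Pi_M)$ of $G_K$. We put
$$w(\psi):=k_{\mathrm{id}}(\psi\circ\alpha),\qquad \nu_M(\tau):=w(\ell_{\tau})\quad(\tau\in\Sigma_M).$$
The form $w$ is linear, and it is not changed by restriction to open subgroups. For a character $\delta$ of $M^{\times}$ we put $w(\delta):=w(\log\delta)$. Thus $\Phi(\delta)=e^{w(\delta)T}$ for each character $\delta$ of $\Pi$.

\begin{lemma}\label{nu}
The following hold.
\begin{itemize}
\item[(1)] We have $w(\psi)=\sum_{\tau\in\Sigma_M}\nu_M(\tau)k_{\tau}(\psi)$.
\item[(2)] If $M\subseteq M'$, then $\nu_M(\tau)$ is the sum of $\nu_{M'}(\tau')$ over the extensions $\tau'$ of $\tau$.
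\item[(3)] If $M/L$ is Galois and $g\in G_K$, then $\nu_M(g\tau\alpha(g)^{-1})=g(\nu_M(\tau))$.
\item[(4)] If $\alpha$ is induced by $\iota$, then $\nu_M(\tau)$ is $1$ for $\tau=\iota|_M$ and $0$ otherwise.
\end{itemize}
\end{lemma}
\begin{proof}
For small $a$, the character $\exp(av_L)$ of $\Pi$ is unramified, hence crystalline. So $w(v_L)=0$ by (\ref{constant}). The restriction of $v_L$ to $\Pi_M$ is a non-zero multiple of $v_M$. Thus $w(v_M)=0$, which is (1).

Restriction to an open subgroup corresponds to composition with the norm, and $\ell_{\tau}\circ N_{M'/M}=\sum_{\tau'}\ell_{\tau'}$. This gives (2). Applied to the extension $K\iota(M)/\iota(M)$, the same formula gives (4).

For a $\Qpbar$-valued homomorphism $\psi$ on an open subgroup of $G_K$, put ${}^g\psi(h):=g(\psi(g^{-1}hg))$. By the functoriality of the reciprocity map, this semilinear operation preserves valuations and sends $\ell_{\sigma}$ to $\ell_{g\sigma g^{-1}}$. So $k_{\mathrm{id}}({}^g\psi)=g(k_{\mathrm{id}}(\psi))$. For the same reason, ${}^g(\ell_{\tau}\circ\alpha)=\ell_{g\tau\alpha(g)^{-1}}\circ\alpha$. This proves (3).
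\end{proof}

\subsection{deformations with constant parameters}
Let $B_N$ be the closed polydisc of radius $p^{-N}$ around $0$ in the affine space $H$, with respect to the basis $v_L,\ell_{\tau}$. If $N$ is large, then $\exp(\psi)$ is a character of $\Pi$ for each $\psi\in B_N$. It is algebraic if all the $k_{\tau}(\psi)$ lie in $(q-1)p^N\mathbb{Z}$, and we call such points $\psi$ \emph{integral}. The integral points are Zariski dense in $B_N$.

\begin{lemma}\label{spread}
Let $(V,\cF)$ be a good pair with parameters $\delta_1,\dots,\delta_n$, and let $\xi\in\rH^1(\mathfrak{n}(\cF))$. For large $N$ and a small closed disc $\mathbb{D}$ with coordinate $z$, there is a triangulated representation $\mathcal{V}$ of $\Pi$ over $B_N^n\times\mathbb{D}$ with the following properties.
\begin{itemize}
\item[(1)] Its parameters are $\delta_i\exp(\psi_i)$, where $\psi_i$ is the coordinate on the $i$-th factor $B_N$. They are generic at every point.
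\item[(2)] Its restriction to the subspace $\psi_1=\cdots=\psi_n=z^2=0$ is $V_{\xi}$ with its triangulation.
\end{itemize}
\end{lemma}
\begin{proof}
The parameters are generic everywhere for large $N$, by the finiteness property of $\mathcal{S}$. Let $A$ be the ring of functions on $B_N^n\times\mathbb{D}$, and let $A\rightarrow E[\varepsilon]$ be the surjection defined by the subspace in (2). The module $D(V_{\xi})$ has a filtration $(\widetilde{D}_i)_i$ with graded pieces $\cR_{E[\varepsilon]}(\delta_i)$. We lift $\widetilde{D}_i$ to a module $\mathcal{D}_i$ over $\cR_A$ by induction on $i$.

Given $\mathcal{D}_{i-1}$, let $\mathcal{M}$ be its twist by $\delta_i^{-1}\exp(-\psi_i)$. The fiber of $\mathcal{M}$ at the origin has no $\rH^2$, by Theorem \ref{families} (3). By Theorem \ref{families} (1), we can shrink the polydisc so that $\rH^2(\mathcal{M})=0$, and then
$$\rH^1(\mathcal{M})\otimes_AE[\varepsilon]\isom\rH^1(\mathcal{M}\otimes_AE[\varepsilon]).$$
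So the class of the extension $\widetilde{D}_i$ lifts to $\rH^1(\mathcal{M})$, and the lift defines $\mathcal{D}_i$.

After shrinking again, $\mathcal{D}_n=D(\mathcal{V})$ for a representation $\mathcal{V}$ of $G_L$, by Theorem \ref{families} (2). Since $G_L$ is compact, on a smaller polydisc the matrices of $\mathcal{V}$ in a suitable basis are integral and congruent modulo $p$ to those of $V$. Then $\Gal(\overline{L}/\Lt)$ acts through a pro-$p$ group, so $\mathcal{V}$ factors through $\Pi$.
\end{proof}

Taking $\xi=0$, we see in particular that if we multiply the parameters of a good pair by unramified characters close enough to $1$, then we obtain the parameters of another good pair. We call this operation a \emph{perturbation}.

\begin{prop}\label{vanish}
For a good pair $(V,\cF)$, the map $\lambda_V$ vanishes on the image of $\rH^1(\mathfrak{n}(\cF))$.
\end{prop}
\begin{proof}
Take $\xi$ and $\mathcal{V}$ as in Lemma \ref{spread}. Let $Z\subseteq B_N^n$ be the set of tuples of integral points for which $k_{\tau}(\delta_i)+k_{\tau}(\psi_i)$ is strictly decreasing in $i$ for all $\tau$. The $p$-adic closure of $Z$ contains all the points with coordinates in $p^N\Zp$, so $Z$ is Zariski dense. For $y\in Z$, the fibers of $\mathcal{V}$ on $\{y\}\times\mathbb{D}$ are crystalline by Lemma \ref{cris}. By (\ref{constant}), the coefficients of $\partial\Phi(\mathcal{V})/\partial z$ vanish on $Z\times\mathbb{D}$, hence everywhere. The value of this derivative at the origin is $\lambda_V(\xi)$.
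\end{proof}

By this proposition and (\ref{borel}), there are unique linear maps $c_i(V,\cF):H\rightarrow E[[T]]$ such that
\begin{equation}\label{ci}
\lambda_V(\xi)=\sum_{i=1}^nc_i(V,\cF)(\psi_i)
\end{equation}
for every $\xi\in\rH^1(\mathfrak{b}(\cF))$ with image $(\psi_i)_i\in H^n$.

\subsection{comparison of two representations}

\begin{prop}\label{collide}
Let $(V,\cF)$ and $(V',\cF')$ be good pairs with parameters $(\delta_a)_a$ and $(\delta'_b)_b$. If $\delta_i=\delta'_j$, then $c_i(V,\cF)=c_j(V',\cF')$.
\end{prop}
\begin{proof}
We first reduce to the case where the two tuples together form a generic tuple. Perturb the parameters of $V$ other than $\delta_i$. Since $\mathcal{S}$ is countable and $\delta_i=\delta'_j$, we can do this so that the new tuple is generic together with $(\delta_a)_a$, and also together with $(\delta'_b)_b$. It suffices to compare each of the two given pairs with the new one.

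Now put $U:=V\oplus V'$ and $D:=D(U)$, and consider the submodules
$$D^-:=D_{i-1}\oplus D'_{j-1},\qquad D^+:=D_i\oplus D'_j.$$
We have $D^+/D^-=\cR(\delta_i)\otimes_EE^2$. Let $P:=\Hom_{\cR}(D/D^-,D^+)\subseteq\End_{\cR}(D)$, and let
$$\mathrm{pr}:P\rightarrow\End_{\cR}(D^+/D^-)=\cR\otimes_E\mathrm{M}_2(E)$$
be the natural surjection. Its kernel is a successive extension of modules $\cR(\eta)$, where each $\eta$ is a quotient of two parameters. So the kernel has no $\rH^2$, and the map
$$\mathrm{pr}_*:\rH^1(P)\rightarrow H\otimes_E\mathrm{M}_2(E)$$
is surjective.

Let $X\in\mathrm{M}_2(E)$ be nilpotent and non-zero. Let $D^X\subseteq D^+$ be the inverse image of $\cR(\delta_i)\otimes\ker(X)$. Using $\cF$ and $\cF'$, we complete $D^-\subseteq D^X\subseteq D^+$ to a triangulation $\cF_X$ of $U$. Then $(U,\cF_X)$ is a good pair. An element of $P_X:=\mathrm{pr}^{-1}(\cR\otimes X)$ sends $D$ into $D^+$, $D^+$ into $D^X$, $D^X$ into $D^-$, and $D^-$ to zero. Hence $P_X\subseteq\mathfrak{n}(\cF_X)$. The image of $\rH^1(P_X)$ in $\rH^1(P)$ is $\mathrm{pr}_*^{-1}(H\otimes X)$, so $\lambda_U$ vanishes on this subspace by Proposition \ref{vanish}. The nilpotent matrices span $\mathfrak{sl}_2(E)$, and $\mathrm{pr}_*$ is surjective. Therefore $\lambda_U$ vanishes on $\mathrm{pr}_*^{-1}(H\otimes\mathfrak{sl}_2(E))$.

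The two diagonal blocks of $P$ are
$$\Hom_{\cR}(D(V)/D_{i-1},D_i)\subseteq\mathfrak{b}(\cF),\qquad\Hom_{\cR}(D(V')/D'_{j-1},D'_j)\subseteq\mathfrak{b}(\cF').$$
Given $\psi\in H$, choose classes $\xi$ and $\xi'$ in $\rH^1$ of these blocks which both map to $\psi$. Then $\mathrm{pr}_*(\xi,-\xi')=\psi\otimes\mathrm{diag}(1,-1)$. By the additivity of $\Phi$ and (\ref{ci}), we obtain
$$0=\lambda_U(\xi,-\xi')=\lambda_V(\xi)-\lambda_{V'}(\xi')=c_i(V,\cF)(\psi)-c_j(V',\cF')(\psi).$$
\end{proof}

Let $\Delta$ be the set of the characters $L^{\times}\rightarrow\Qpbar^{\times}$ which occur as parameters of good pairs. By Proposition \ref{collide}, each $\delta\in\Delta$ determines a linear map $c_{\delta}$ on $H$. Every algebraic character $\theta$ of $\Pi$ lies in $\Delta$, and the formula for $\Phi$ in rank one gives
\begin{equation}\label{rankone}
c_{\theta}(\psi)=Tw(\psi)e^{w(\theta)T}.
\end{equation}

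\begin{lemma}\label{tensor}
The set $\Delta$ is a group. For $\delta\in\Delta$ and $\psi\in H$, the following hold.
\begin{itemize}
\item[(1)] For any good pair $(W,\mathcal{G})$ with parameters $(\eta_b)_b$, we have
$$\sum_bc_{\delta\eta_b}(\psi)=c_{\delta}(\psi)\Phi(W).$$
\item[(2)] For any $\eta\in\Delta$ and $\psi'\in H$, we have
$$Tw(\psi')c_{\delta\eta}(\psi)=c_{\delta}(\psi)c_{\eta}(\psi').$$
\end{itemize}
\end{lemma}
\begin{proof}
The dual of a good pair is good, so $\Delta$ is stable under inversion. Take a good pair $(V,\cF)$ with $\delta_i=\delta$. After perturbing its other parameters, we may assume that the tuple $(\delta_a\eta_b)_{a,b}$ is generic. Then $V\otimes W$ with the lexicographic triangulation is a good pair. So $\Delta$ is stable under products. By (\ref{borel}), there is a triangulated deformation $V_{\xi}$ in which $\delta_i$ is multiplied by $1+\varepsilon\psi$ and the other parameters are constant. Comparing the coefficients of $\varepsilon$ in $\Phi(V_{\xi}\otimes W)=\Phi(V_{\xi})\Phi(W)$, we obtain (1).

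In particular, $c_{\delta\theta}=e^{w(\theta)T}c_{\delta}$ for all $\delta\in\Delta$ and all algebraic characters $\theta$ of $\Pi$. To prove (2), choose $(W,\mathcal{G})$ with $\eta_j=\eta$. Lemma \ref{spread} gives a triangulated family $(W_y)_{y\in B_N}$ with $W_0=W$, in which $\eta_j$ is replaced by $\eta\exp(y)$ and the other parameters are constant. For integral $y$, part (1) applied to $W_y$ reads
$$e^{w(y)T}c_{\delta\eta}(\psi)+\sum_{b\not=j}c_{\delta\eta_b}(\psi)=c_{\delta}(\psi)\Phi(W_y).$$
The coefficients of both sides are analytic in $y$, so the equality holds on all of $B_N$. Its derivative at $y=0$ in the direction $\psi'$ is (2).
\end{proof}

\subsection{computation of the differential}

\begin{prop}\label{formula}
For all $\delta\in\Delta$ and $\psi\in H$, we have
$$c_{\delta}(\psi)=Tw(\psi)e^{w(\delta)T}.$$
If $\nu_L\not=0$, then $\Phi(W)=\sum_be^{w(\eta_b)T}$ for every good pair $(W,\mathcal{G})$ with parameters $(\eta_b)_b$.
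\end{prop}
\begin{proof}
If $\nu_L=0$, then Lemma \ref{tensor} (2) gives $c_{\delta}(\psi)^2=0$, and we are done. So we assume that $\nu_L\not=0$, and we choose $\psi_0\in H$ with $w(\psi_0)=1$. The constant term of $\Phi$ is the rank, so $u_{\delta}:=c_{\delta}(\psi_0)/T$ is a power series. By (\ref{rankone}) we have $u_1=1$, and Lemma \ref{tensor} gives
\begin{equation}\label{u}
c_{\delta}(\psi)=Tw(\psi)u_{\delta},\qquad u_{\delta\eta}=u_{\delta}u_{\eta},\qquad\Phi(W)=\sum_bu_{\eta_b}.
\end{equation}
It remains to show that $u_{\delta}=e^{w(\delta)T}$.

For matrices $\Theta$ and $\Theta'$ over $E$, the coefficient of $\varepsilon$ in $\mathrm{tr}\exp(T(\Theta+\varepsilon\Theta'))$ is $T\,\mathrm{tr}(\Theta'\exp(T\Theta))$. Hence $u_{\delta}$ lies in the ring $\bigoplus_{a\in\Qpbar}\Qpbar[T]e^{aT}$, and it is a unit there by (\ref{u}). This ring is the group algebra of a torsion free abelian group over $\Qpbar[T]$, so its units are the non-zero constant multiples of the $e^{aT}$. The coefficient of $T$ in $\Phi(V_{\xi})$ is $w(\det V_{\xi})$, which shows that $u_{\delta}(0)=w(\psi_0)=1$. Thus $u_{\delta}=e^{h(\delta)T}$ for a homomorphism $h:\Delta\rightarrow\Qpbar$.

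If $v(\delta(\pi))=0$, then a positive power of $\delta$ has values in the principal units, so it is a character of $\Pi$. In this case $h(\delta)=w(\delta)$ by (\ref{rankone}). Therefore $h-w$ factors through a subgroup of $\mathbb{Q}$, and there is $\beta\in\Qpbar$ such that
$$h(\delta)=w(\delta)+\beta v(\delta(\pi))\qquad(\delta\in\Delta).$$
We show that $\beta=0$. By (\ref{u}), the numbers $h(\eta_b)$ are Sen weights of $\alpha^*W$.

Assume condition (iii). Let $M\subseteq\Lt$ be the unramified extension of $L$ of degree $r=p^m$, where $m\geqq1$, and fix $\tau\in\Sigma_M$. Let $\chi$ be the character of $M^{\times}$ which is $\tau^{q^r-1}$ on the units and $1$ on $\pi$. It is a crystalline character of $\Pi_M$. So $W:=\mathrm{Ind}_{\Pi_M}^{\Pi}\chi$ is crystalline, and among its weights at all the embeddings exactly one is non-zero, namely $q^r-1$. Since $W\otimes\ur(\zeta)\isom W$ whenever $\zeta^r=1$, the eigenvalues of $\varphi^f$ are the $r$ numbers $\zeta\phi$ for a single $\phi$. In particular, any triangulation of $W$ gives a good pair. The product of the parameters is $\det W$, so $rv(\phi)+q^r-1=0$. As $r\geqq2$, one of the parameters $\eta$ is unramified. Then
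$$h(\eta)=-\beta(q^r-1)/p^m$$
is an integer. Thus $\beta\in p^m\Zp$ for all $m$, and $\beta=0$.

Assume instead that $\Pi=G_L$ and that (iv) holds. The crystalline representations of $G_{\Qp}$ with weights $0,-1$ and Frobenius polynomial $X^2-aX+p$ form a family over the open disc $v(a)>0$ \cite{BLZ04}. Let $W_a$ be their restrictions to $G_L$. By (\ref{constant}), the Sen weights of $\alpha^*W_a$ at $\mathrm{id}$ do not depend on $a$. For $0<v(a)<v(p)/2$, a triangulation of $W_a$ gives a good pair. One of its parameters is $x^{\mathbf{k}}\ur(\phi)$, with $\mathbf{k}\in\{0,-1\}^{\Sigma_L}$ and $v(\phi)=fv(a)$. So $\beta v(a)$ takes only finitely many values, and again $\beta=0$.
\end{proof}

\begin{lemma}\label{single}
There is at most one $\tau\in\Sigma_L$ with $\nu_L(\tau)\not=0$.
\end{lemma}
\begin{proof}
We may assume that $\nu_L\not=0$. Let $\tau\not=\tau'$ be two embeddings. Choose characters $\chi_1$ and $\chi_2$ of $\Pi$ which are $\tau^{q-1}$ and $\tau'^{\,q-1}$ on the units, and whose Frobenius eigenvalues $\phi_1$ and $\phi_2$ are distinct. Note that $v(\phi_1)=v(\phi_2)$. The character $\chi_1/\chi_2$ has a positive weight, so there is a non-split crystalline extension
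$$0\rightarrow\chi_1\rightarrow W\rightarrow\chi_2\rightarrow0.$$
It is a representation of $\Pi$, and both of its triangulations give good pairs. The first has the parameters $\chi_1,\chi_2$.

Let $e_1$ and $e_2$ be the eigenlines of $\varphi^f$ for $\phi_1$ and $\phi_2$. At $\tau'$, the line $\mathrm{Fil}^0$ is $e_1$. At $\tau$, the line $\mathrm{Fil}^0$ is not $e_2$, because otherwise $W$ would split. At the other embeddings both weights are zero. So, in the triangulation which begins with $e_2$, the first parameter has weight $q-1$ at both $\tau$ and $\tau'$, and the second parameter is unramified. Put $a:=(q-1)\nu_L(\tau)$ and $a':=(q-1)\nu_L(\tau')$. Proposition \ref{formula}, applied to the two triangulations, gives
$$e^{aT}+e^{a'T}=\Phi(W)=e^{(a+a')T}+1.$$
Thus $(e^{aT}-1)(e^{a'T}-1)=0$, and one of $a$ and $a'$ is zero.
\end{proof}

By this lemma, there are $\tau_0\in\Sigma_L$ and $\kappa\in\Qpbar$, possibly zero, such that $w=\kappa k_{\tau_0}$ on $H$. Let $\Phi_0(V)$ be the series obtained from $\ch_{\tau_0}(V)$ by substituting $\kappa T$ for $T$.

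\begin{thm}\label{rigid}
Let $V$ be an $E$-representation of $\Pi$ with $\rH^2(G_L,\End(V))=0$. Then $(\Phi-\Phi_0)(V_{\xi})=(\Phi-\Phi_0)(V)$ for every $\xi\in\rH^1(G_L,\End(V))$.
\end{thm}
\begin{proof}
Choose a lattice in $V$ with a basis, and let $\bar{\rho}$ be its reduction. The universal framed deformation of $\bar{\rho}$ factors through $\Pi$. So each coefficient $\Psi$ of $\Phi-\Phi_0$ is an analytic function on $\mathcal{X}:=\mathcal{X}_{\bar{\rho}}$. We have to show that $d\Psi$ vanishes at $V$.

Let $W$ be a benign point of $\mathcal{X}$. Each of its triangulations $\mathcal{G}$ gives a good pair; let $\eta_i$ be the parameters. Take $\xi\in\rH^1(\mathfrak{b}(\mathcal{G}))$ with image $(\psi_i)_i$. By (\ref{ci}) and Proposition \ref{formula}, the derivative of $\Phi$ along $\xi$ is
$$\sum_iT\kappa k_{\tau_0}(\psi_i)\,e^{\kappa k_{\tau_0}(\eta_i)T}.$$
By (\ref{sentri}), this is also the derivative of $\Phi_0$. So $d\Psi$ vanishes at $W$, by Theorem \ref{fern} (1).

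Put $d_0:=(\dim V)^2([L:\Qp]+1)$, and consider the coherent sheaf $\mathcal{N}:=\Omega^1_{\mathcal{X}}/\mathcal{O}_{\mathcal{X}}d\Psi$. The points at which the fiber of $\mathcal{N}$ has dimension at least $d_0$ form a Zariski closed subset. This subset contains the benign points by Theorem \ref{fern} (3), so it is all of $\mathcal{X}$ by Theorem \ref{fern} (2). At $V$, the fiber of $\Omega^1_{\mathcal{X}}$ has dimension exactly $d_0$. Hence $d\Psi$ is zero in this fiber.
\end{proof}

\section{Geometricity of homomorphisms and of tensor functors}

We now prove the theorems stated in the introduction. In the next two lemmas, $\alpha$ is as in \S3.

\begin{lemma}\label{support}
Let $M\subseteq\Lt$ be a finite Galois extension of $L$. If $\kappa=0$, then $\nu_M=0$. If $\kappa\not=0$, then $\nu_M$ is non-zero at exactly one element of $\Sigma_M$.
\end{lemma}
\begin{proof}
Put $n:=[M:L]$. Fix $\tau\in\Sigma_M$, and consider the family
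$$V_s:=\mathrm{Ind}_{\Pi_M}^{\Pi}\exp(s\ell_{\tau})$$
over a small disc around $s=0$. Its restriction to $\Pi_M$ is the sum of the characters $\exp(s\ell_{\tau'})$, where $\tau'$ runs over the $n$ embeddings which agree with $\tau$ on $L$. Hence
$$\Phi(V_s)=\sum_{\tau'}e^{s\nu_M(\tau')T},\qquad
\Phi_0(V_s)=\begin{cases}e^{s\kappa T}+n-1&\text{if }\tau|_L=\tau_0,\\ n&\text{otherwise.}\end{cases}$$
The Sen weights of $V_s$ lie in $\{0,s\}$, and those of $V_s(1)$ lie in $\{1,s+1\}$. So $\Hom_{G_L}(V_s,V_s(1))=0$, and $\rH^2(G_L,\End(V_s))=0$ by Tate duality. By Theorem \ref{rigid}, the derivative of $(\Phi-\Phi_0)(V_s)$ with respect to $s$ is zero. Its value at $s=0$ is also zero, so $\Phi(V_s)=\Phi_0(V_s)$. Therefore the numbers $\nu_M(\tau')$ are $\kappa,0,\dots,0$ if $\tau|_L=\tau_0$, and they all vanish otherwise.
\end{proof}

\begin{lemma}\label{tame}
If $\kappa=0$, then $\alpha$ is trivial on the wild inertia group $P_K$.
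\end{lemma}
\begin{proof}
By Lemmas \ref{nu} and \ref{support}, the form $w$ vanishes on $\Hom(\Pi_M,\Qpbar)$ for every $M$. Let $\psi:\Pi_M\rightarrow\Zp$ be a homomorphism, and write $\alpha^{-1}(\Pi_M)=G_{K'}$. On the units of $K'$, the homomorphism $\psi\circ\alpha$ has the form $y\mapsto\mathrm{Tr}_{K'/\Qp}(a\log y)$ with $a\in K'$, and $a=w(\psi)=0$. So $\psi\circ\alpha$ is unramified. Thus, for every $M$,
\begin{equation}\label{killed}
\text{$\alpha(P_K)\cap\Pi_M$ is killed by all the homomorphisms $\Pi_M\rightarrow\Zp$.}
\end{equation}

Suppose that $\alpha(P_K)$ contains an element $\gamma\not=1$. Choose a finite Galois extension of $L$ in $\Lt$ on which $\gamma$ acts non-trivially, and let $M$ be its subfield fixed by $\gamma$. Since $P_K$ is a pro-$p$ group, there is a homomorphism $\bar{\psi}:\Pi_M\rightarrow\mathbb{Z}/p$ with $\bar{\psi}(\gamma)\not=0$.

The maximal abelian pro-$p$ quotient of $\Pi_M$ is the pro-$p$ completion of $M^{\times}$, which is isomorphic to $\mu(M)\times\Zp^{[M:\Qp]+1}$. So $M$ has at least $p+1$ extensions of degree $p$ which lie in $\Zp$-extensions. At most one of them contains a new $p$-power root of unity. Choose one of them, $M'$, with $\mu(M')=\mu(M)$. By (\ref{killed}) for $M$, we have $\gamma\in\Pi_{M'}$. By (\ref{killed}) for $M'$, the image of $\gamma$ in the pro-$p$ completion of $M'^{\times}$ is an element $\zeta\in\mu(M')=\mu(M)$. Its image in the pro-$p$ completion of $M^{\times}$ is then $N_{M'/M}(\zeta)=\zeta^p$. This contradicts $\bar{\psi}(\gamma)\not=0$.
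\end{proof}

\begin{thm}\label{main}
Conditions $\mathrm{(i)}$, $\mathrm{(ii)}$ and $\mathrm{(iii)}$ of Theorem \ref{A} are equivalent, and they are equivalent to $\mathrm{(iv)}$ if $\Pi=G_L$. A geometric homomorphism is induced by a unique embedding.
\end{thm}
\begin{proof}
If $\alpha$ is geometric, then $\alpha^*V$ is the restriction of $V$ to a finite extension. If $\alpha(P_K)=1$, then inertia acts on $\alpha^*V$ through a compact linear group of order prime to $p$, which is finite. So (i) implies (ii). Clearly (ii) implies (iii), and (iii) implies (iv).

Conversely, let $\alpha$ be as in \S3. If $\kappa=0$, we apply Lemma \ref{tame}. If $\kappa\not=0$, then for each finite Galois extension $M\subseteq\Lt$ of $L$ there is a unique $\iota_M\in\Sigma_M$ with $\nu_M(\iota_M)\not=0$, by Lemma \ref{support}. These embeddings are compatible by Lemma \ref{nu} (2), so they define $\iota:\Lt\hookrightarrow\overline{K}$. By Lemma \ref{nu} (3) and the uniqueness of $\iota_M$, we have $g\iota\alpha(g)^{-1}=\iota$ for all $g\in G_K$. So $\alpha$ is geometric. The last statement follows from Lemma \ref{nu} (4).
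\end{proof}

\begin{corollary}\label{open}
The following hold.
\begin{itemize}
\item[(1)] An open homomorphism $G_K\rightarrow\Pi$ which pulls back crystalline representations to Hodge-Tate representations is geometric.
\item[(2)] Let $\widetilde{K}$ be a $p$-closed Galois extension of $K$. An isomorphism $\Gal(\widetilde{K}/K)\isom\Gal(\Lt/L)$ with the same property is induced by a unique isomorphism $\Lt\isom\widetilde{K}$, and this isomorphism maps $L$ onto $K$.
\end{itemize}
\end{corollary}
\begin{proof}
The space $\Hom(G_K/P_K,\Qp)$ has dimension $1$, whereas $\Hom(\Pi_M,\Qp)$ has dimension $[M:\Qp]+1$. So an open homomorphism is not trivial on $P_K$, which proves (1). In (2), let $\iota$ be the embedding given by (1). The same dimension formula gives $[K:\Qp]=[L:\Qp]$, so $\iota(L)=K$. The kernel of $G_K\rightarrow\Pi$ is the subgroup which fixes $\iota(\Lt)$ pointwise, so $\iota(\Lt)=\widetilde{K}$.
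\end{proof}

Finally, we turn to tensor functors. We pass from a functor to a homomorphism by the usual torsor construction of Tannakian theory \cite[\S3]{DM82}, which we carry out over $\Zp$.

\begin{thm}\label{tannaka}
Let $F:\cC_L\rightarrow\cC_K$ be an exact $\Zp$-linear tensor functor which has a ramified value. Then $F$ is isomorphic, as a tensor functor, to the restriction along a unique embedding $L\hookrightarrow K$. This applies to every $\Zp$-linear tensor equivalence, and the embedding is then an isomorphism.
\end{thm}
\begin{proof}
Let $\cA$ be the ring of the functions $G_L\rightarrow\Zp$ which are matrix coefficients of crystalline $\Qp$-representations. Under right translation it is a filtered union of objects of $\cC_L$, and left translation commutes with this structure. The ring $\cA/p$ is a subalgebra of the algebra $C(G_L,\mathbb{F}_p)$ of continuous functions. Every representation of $G_L$ over $\overline{\mathbb{F}}_p$ has a crystalline lift \cite[Theorem 6.4.4]{EG23}, so this subalgebra separates points. Hence $\cA/p=C(G_L,\mathbb{F}_p)$.

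We extend $F$ to filtered unions and put $\cB:=F(\cA)$. This is a flat commutative $\Zp$-algebra with commuting actions of $G_K$ and $G_L$, the latter coming from left translation. The module $\cA/\Zp$ is torsion free and $F$ is exact, so $\cB/\Zp$ is torsion free. In particular, $\cB/p\not=0$.

For $\Lambda\in\cC_L$, we view the elements of $\Lambda\otimes\cA$ as functions $b:G_L\rightarrow\Lambda$. The map $b\mapsto(\gamma\mapsto\gamma b(\gamma))$ identifies the diagonal action on $\Lambda\otimes\cA$ with the action on the factor $\cA$ alone. Applying $F$, we obtain a $\cB$-linear isomorphism
\begin{equation}\label{period}
F(\Lambda)\otimes_{\Zp}\cB\isom\Lambda\otimes_{\Zp}\cB,
\end{equation}
which is functorial and compatible with tensor products. It is equivariant for $G_K\times G_L$, where $G_L$ acts trivially on $F(\Lambda)$ and $G_K$ acts trivially on $\Lambda$.

Take $\Lambda=\cA$ in (\ref{period}), and specialize along a homomorphism from $\cB/p$ to a field $k$. We obtain $(\cB/p)\otimes k\isom C(G_L,k)$ as algebras with $G_L$-action. Thus $\cB/p$ is a union of finite \'etale $\mathbb{F}_p$-algebras, and its spectrum is a $G_L$-torsor. In particular, $\cB/p$ is perfect, so the $p$-adic completion of $\cB$ is its ring of Witt vectors. It follows that the set of ring homomorphisms $\cB\rightarrow W(\overline{\mathbb{F}}_p)$ is a principal homogeneous space under $G_L$. Fix one of them, $y$. Its stabilizer in $G_K\times G_L$ is closed, so it is the graph of a continuous homomorphism $\alpha:G_K\rightarrow G_L$. Specializing (\ref{period}) along $y$, we obtain $G_K$-equivariant isomorphisms
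$$F(\Lambda)\otimes_{\Zp}W(\overline{\mathbb{F}}_p)\isom\alpha^*\Lambda\otimes_{\Zp}W(\overline{\mathbb{F}}_p),$$
where $G_K$ acts trivially on the coefficients. Two representations which become isomorphic after an extension of the coefficient field are isomorphic. So $\alpha^*\Lambda[1/p]$ is isomorphic to the crystalline representation $F(\Lambda)[1/p]$, and Theorem \ref{main} applies to $\alpha$.

If $\alpha(P_K)=1$, then every $F(\Lambda)$ is crystalline with finite image of inertia, hence unramified. This is excluded, so $\alpha$ is induced by a unique $\iota$. The composite of $y$ with the Frobenius of $W(\overline{\mathbb{F}}_p)$ has the form $y\circ\gamma$ with $\gamma\in G_L$, and it has the same stabilizer as $y$. So $\gamma$ centralizes $\alpha(G_K)$. Then $\iota\gamma$ also induces $\alpha$, which forces $\gamma=1$. Hence $y$ has values in $\Zp$, and (\ref{period}) specializes to an isomorphism of tensor functors $F\isom\alpha^*$.

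The embedding $\iota|_L$ is determined by $F$. Indeed, by Lemma \ref{nu} (4) it can be read off from the weights of the image under $F$ of a Lubin-Tate module with its $\mathcal{O}_L$-action.

A sequence $\Lambda'\rightarrow\Lambda\rightarrow\Lambda''$ in $\cC_L$ is short exact if and only if the first map is a kernel of the second and the second is a cokernel of the first. So an equivalence is exact, and it clearly has a ramified value. Applying the result also to its inverse, we obtain $[K:\Qp]=[L:\Qp]$. So the embedding is an isomorphism.
\end{proof}

\end{document}
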